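\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Pp}{\mathcal P}
\newcommand{\hh}{\mathfrak h}
\newcommand{\BB}{\mathfrak B}
\newcommand{\DD}{\mathsf D}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title[Exact normal form and sharp well-posedness]{Exact normal form and sharp well-posedness for the Kirchhoff-Poho\v zaev equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, near the origin of $H^s\times H^{s-1}$, the Kirchhoff-Poho\v zaev equation on $\T^n$ is conjugate to a resonant normal form with no remainder, provided $s\ge3/2$ for $n=1$ and $s\ge2$ for $n\ge2$. In particular all small solutions are almost periodic. Both thresholds are optimal. We also prove global well-posedness, for every $s\ge1$, in the class of solutions that conserve the energy. Conservation of energy, and hence uniqueness, is automatic if and only if $s>9/8$. The counterexample at $s=9/8$ applies to the classical Kirchhoff equation as well.
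\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Kirchhoff-Poho\v zaev equation
\begin{equation}\label{KP}
\partial_{tt}u-q^{-2}\Delta u=0,\qquad q:=1+c\int_{\T^n}|\nabla u|^2dx,\qquad c\in\R\setminus\{0\},
\end{equation}
on the torus $\T^n$. The mean of $u$ decouples, so we take $(u,v)=(u,\partial_tu)$ in the space of real zero-mean functions
\[
X^s:=H^s_0(\T^n)\times H^{s-1}_0(\T^n),\qquad s\ge1.
\]
We write $\Pp^s:=\{(u,v)\in X^s:q>0\}$; this is all of $X^s$ if $c>0$. For $s<1$ the coefficient $q$ is not defined. The energy is
\[
H(u,v)=\frac12\int_{\T^n}v^2dx-\frac1{2cq}.
\]

Haus and Marrocco \cite{HM} put \eqref{KP} in normal form, up to a remainder of order seven, near the origin of $X^s$ for $s\ge s_0$, where
\[
s_0:=\begin{cases}3/2&\text{if }n=1,\\ 2&\text{if }n\ge2\end{cases}
\]
(in their notation $s_0=m_0+\frac12$). For data of size $\varepsilon$ they deduced existence, and stability of the superactions, up to times of order $\varepsilon^{-6}$. They asked whether the same structure persists at all orders. Since then, for $n=1$, a formal normal form has been obtained at all orders, and a convergent one on each finite set of Fourier modes \cite{BHMP}. Global well-posedness has been proved for $s\ge3/2$, together with existence, but not uniqueness, for $s\geq 1$ \cite{CKV}.

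Our aim is to remove the remainder altogether, in every dimension, and to solve the Cauchy problem for all $s\ge1$. In both problems we find the exact regularity threshold.

\subsection{Main results}

Let $\Lambda:=\sqrt{-\Delta}$ and $\Sigma:=\{|k|:k\in\Z^n\setminus\{0\}\}$. For $\omega\in\Sigma$ let $E_\omega$ be the real eigenspace of $\Lambda$, and let $u_\omega$ be the component of $u$ in it. The normal form lives in $h^s:=H_0^{s-1/2}(\T^n,\C)$. The group
\[
\G:=\prod_{\omega\in\Sigma}\big(U(1)\times O(E_\omega)\big)
\]
acts on $\zeta\in h^s$ by multiplying each $\zeta_\omega$ by a phase and applying an orthogonal map to its real and imaginary parts. It contains the flow of $\mathcal D_1:=-i\Lambda$, and it preserves the \emph{superactions} $\|\zeta_\omega\|_{L^2}^2$.

\begin{theorem}[Exact normal form]\label{thm:nf}
There are $r,C>0$, depending only on $c$, and a homeomorphism $\Phi$ of $\mathcal B:=\{\|\zeta\|_{h^{s_0}}<r\}$ onto a neighborhood $\mathcal U$ of the origin in $X^{s_0}$, such that the following holds for every $s\ge s_0$.
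\begin{enumerate}
\item[(i)] $\Phi$ is a homeomorphism of $\mathcal B\cap h^s$ onto $\mathcal U\cap X^s$, and
$C^{-1}\|\zeta\|_{h^s}\le\|\Phi(\zeta)\|_{X^s}\le C\|\zeta\|_{h^s}$.
\item[(ii)] $\Phi$ conjugates the flow of \eqref{KP} to the flow of
\begin{equation}\label{NF}
\partial_t\zeta=\big(1+\mathcal F(\zeta)\big)\big(\mathcal D_1\zeta+\mathcal Z(\zeta)\big).
\end{equation}
Here $\mathcal F$ is a real analytic $\G$-invariant function, $\mathcal Z$ is a real analytic $\G$-equivariant vector field, and
\[
|\mathcal F(\zeta)|\le C\|\zeta\|_{h^{s_0}}^2,\qquad \|\mathcal Z(\zeta)\|_{h^s}\le C\|\zeta\|_{h^{s_0}}^2\|\zeta\|_{h^s}.
\]
\item[(iii)] Every solution of \eqref{NF} has the form $\zeta_\omega(t)=e^{t\Xi_\omega}\zeta_\omega(0)$, with $\Xi_\omega\in i\R\oplus\mathfrak o(E_\omega)$ depending on $\zeta(0)$. In particular the superactions and all Sobolev norms are constant. If $n=1$, each Fourier coefficient of $\zeta$ rotates with constant frequency.
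\end{enumerate}
\end{theorem}

\begin{remark}
If one does not ask $\mathcal F$ to be invariant (it is not in \cite{HM}), then $\Phi$ can be taken analytic, by omitting the step in Section \ref{sec:second}. This gives \cite[Theorem 1.1]{HM} with $\mathcal R_{\ge7}=0$ and with $\mathcal Z$ resonant at all orders. We do not claim that $\Phi$ is symplectic.
\end{remark}

\begin{corollary}\label{cor}
Let $s\ge s_0$ and let $(u_0,v_0)\in X^s$ have sufficiently small $X^{s_0}$ norm $\varepsilon$. Then the solution is almost periodic in time with values in $X^s$. Moreover $I_\omega:=\omega^2\|u_\omega\|_{L^2}^2+\|v_\omega\|_{L^2}^2$ satisfies
\[
|I_\omega(t)-I_\omega(0)|\le C\varepsilon^2I_\omega(0)\qquad\text{for all }t\in\R,\ \omega\in\Sigma .
\]
\end{corollary}

In \cite{HM} the threshold $s_0$ comes from small divisors. It turns out to be a property of the dynamics.

\begin{theorem}[Optimality of $s_0$]\label{thm:sharp}
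Let $1\le s<s_0$ and let $\varepsilon>0$ be small. There are $\omega\in\Sigma$ and a smooth solution of \eqref{KP}, of size $O(\varepsilon)$ in $X^s$ for all times, such that
\begin{gather*}
\|(u_\omega,v_\omega)(0)\|_{X^s}=\varepsilon,\qquad \|(u-u_\omega,v-v_\omega)(0)\|_{X^s}\le\varepsilon^2,\\
\lim_{t\to\pm\infty}(u_\omega,v_\omega)(t)=0 .
\end{gather*}
This solution is not recurrent. Hence no homeomorphism onto a neighborhood of the origin in $X^s$ has the properties (ii) and (iii) of Theorem \ref{thm:nf}.
\end{theorem}

\medskip
\noindent{\bf The Cauchy problem.} A \emph{solution} on an interval $I$ is a pair $(u,\partial_tu)\in C(I;\Pp^1)$ that satisfies \eqref{KP} in the sense of distributions. We call it \emph{conservative} if $H$ is constant along it.

\begin{theorem}[Global well-posedness]\label{thm:gwp}
Let $s\ge1$. Every datum in $\Pp^s$ has a global conservative solution, and this is its only conservative solution on any interval containing $0$. The solution belongs to $C(\R;\Pp^s)$ and depends continuously on the datum in $X^s$, locally uniformly in time.
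\end{theorem}

\begin{theorem}[The threshold $9/8$]\label{thm:98}
\begin{enumerate}
\item[(i)] If $s>9/8$, every solution of \eqref{KP} that is locally bounded in $X^s$ is conservative, and hence unique in that class.
\item[(ii)] Let $f$ be $C^1$ near $0$, with $f(0)=1$ and $f'(0)\ne0$. There are arbitrarily small data in $X^{9/8}$ for which
\begin{equation}\label{genK}
\partial_{tt}u-f\Big(\int_{\T^n}|\nabla u|^2dx\Big)\Delta u=0
\end{equation}
has uncountably many solutions in $C(\R;X^{9/8})$ that do not conserve the energy.
\end{enumerate}
\end{theorem}

Part (ii) covers \eqref{KP} and also the classical Kirchhoff equation, $f(y)=1+y$. Thus the uniqueness question left open in \cite{CKV} has a negative answer in $C(\R;X^1)$, and a positive one among conservative solutions.

\subsection{Historical background}

Kirchhoff-type equations are locally well-posed in $X^{3/2}$, see \cite{AP}. Poho\v zaev \cite{P} singled out \eqref{KP} by finding a conservation law at the level of $X^2$. For $c<0$, Panizzi \cite{Pa} obtained global solutions for $s>3/2$. Boiti and Manfrin \cite{BM} found conservation laws of all orders. The normal form of \cite{HM} builds on that of Baldi and Haus \cite{BH} for the classical equation.

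Campos, Killip and Vi\c san \cite{CKV} and, independently, Bambusi, Haus, Marrocco and Procesi \cite{BHMP} found a generating function for the conservation laws and proved that they are in involution. In \cite{CKV} this function is used to propagate compactness, which gives the existence results quoted above. In \cite{BHMP} the growth of Sobolev norms of smooth solutions is classified by the sign of $H$. The convergent normal form there holds on a ball that depends on the finite Fourier support, and it allows only one pair of modes $\pm k$ on each sphere. Its authors point out that their integrals do not meet the hypotheses of the known infinite-dimensional Vey theorems, such as \cite{KuP}. A Lax pair, whose perturbation determinant is the generating function, is constructed in \cite{Lax}.

The functions $U,V,W,D$ of Section \ref{sec:setting} are, up to normalization, those of \cite{CKV,BHMP,Lax}. Lemma \ref{lem:compact} is essentially \cite[Theorem 1.2]{CKV}; we include a short proof.

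\subsection{Strategy of the proof}

\noindent{\bf Normal form.} After a rescaling and a change of time, \eqref{KP} becomes a cubic Hamiltonian system with a $2\times2$ Lax matrix of Gaudin type. We define actions by contour integrals, as for KdV \cite{KaP}. A factorization argument in the style of \cite{RS} shows that their flows are $2\pi$-periodic. Averaging over the resulting torus action gives the normal form. This is Bochner's linearization, whose role in the convergence of normal forms was brought out by Zung \cite{Z}. The multiplicity of the frequencies is handled by reversibility. A second step removes the change of time.

\medskip
\noindent{\bf Optimality.} An explicit two-mode computation gives orbits that empty one of the modes. Unstable simple modes for Kirchhoff equations were studied in \cite{GG}.

\medskip
\noindent{\bf Uniqueness.} For a conservative solution, the initial datum determines the Weyl function of the string $\ddot\psi=\kappa^2q(t)^{-2}\psi$ up to an exponentially small error. The local inverse spectral theorem of Langer and Woracek \cite{LW} then determines $q(t)$. Inverse spectral theory has been used to prove uniqueness for KdV, for instance in \cite{BDGL}.

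\medskip
\noindent{\bf The exponent $9/8$.} Without energy conservation, the generating function obeys $dD=-2c\,U\,dH$. This identity improves the H\"older exponent of $H$ repeatedly, in the spirit of the estimates of \cite{CET,I} for the Euler equations. The counterexample is a cascade in which each mode steers the previous one by parametric resonance, a mechanism that goes back to \cite{CDS}. The cascade is inspired by convex integration \cite{DS}, but is produced by a feedback law.

\section{Functional setting and conservation laws}\label{sec:setting}

\subsection{Spectral components}
We write $|\cdot|$ and a dot for the $L^2$ norm and scalar product on $E_\omega$, so that $\|(u,v)\|_{X^s}^2=\sum_\omega\omega^{2s-2}I_\omega$. Equation \eqref{KP} reads
\begin{equation}\label{modes}
\dot u_\omega=v_\omega,\qquad \dot v_\omega=-q^{-2}\omega^2u_\omega,\qquad \omega\in\Sigma .
\end{equation}
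Thus a solution is determined by its datum and by the function $q(t)$. We put
\[
\E:=-2cH=q^{-1}-c\|v\|_{L^2}^2 .
\]
A state is \emph{finite} if it has finitely many nonzero components. Finite data reduce \eqref{modes} to a finite-dimensional Hamiltonian system, whose solutions are global. Indeed, for $c>0$ the vector field grows at most linearly, and for $c<0$ the energy bounds $q^{-1}$ and $v$.

\subsection{The generating function}
For $\kappa\ge1$ let
\[
a:=\sum_\omega\frac{\omega^4|u_\omega|^2}{\omega^2+\kappa^2},\qquad b:=\sum_\omega\frac{\omega^2|v_\omega|^2}{\omega^2+\kappa^2},\qquad e_\kappa:=a+b=\sum_\omega\frac{\omega^2I_\omega}{\omega^2+\kappa^2}.
\]
Note that $e_\kappa\to0$ as $\kappa\to\infty$, uniformly on compact subsets of $X^1$. Define
\begin{align*}
U&:=q-ca=1+c\sum_\omega\frac{\kappa^2\omega^2|u_\omega|^2}{\omega^2+\kappa^2},&
V&:=c\sum_\omega\frac{\kappa\,\omega^2\,u_\omega\cdot v_\omega}{\omega^2+\kappa^2},\\
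W&:=q^{-1}-cb=\E+c\sum_\omega\frac{\kappa^2|v_\omega|^2}{\omega^2+\kappa^2},& D&:=UW+V^2 .
\end{align*}
We add a subscript $\kappa$ when needed.

\begin{lemma}\label{lem:gen}
On $\Pp^1$, $U$ lies between $1$ and $q$, one has $V^2\le c(U-1)b$, and
\begin{equation}\label{coer}
\frac aq+\min\{1,q\}\,b\le\frac{1-D}{c}\le\frac aq+\max\{1,q\}\,b .
\end{equation}
Along any solution, $U$, $V$ and $W-\E$ are $C^1$ in time, and
\begin{gather}
\dot U=2\kappa V,\qquad \dot V=\kappa(q^{-2}U-W),\qquad \tfrac d{dt}(W-\E)=-2\kappa q^{-2}V,\label{UVW}\\
\tfrac d{dt}(D-U\E)=-\dot U\E .\label{defect}
\end{gather}
In particular $D$ is constant along conservative solutions.
\end{lemma}

\begin{proof}
The bound on $U$ follows from its two expressions, and the bound on $V$ is the Cauchy-Schwarz inequality. We have $(1-D)/c=a/q+Ub-V^2/c$, and $Ub-V^2/c$ lies between $b$ and $Ub$. This gives \eqref{coer}.

To get \eqref{UVW}, differentiate term by term using \eqref{modes}. The resulting series converge locally uniformly in time, because the solution is continuous in $X^1$. Finally $D-U\E=U(W-\E)+V^2$, and \eqref{defect} follows from \eqref{UVW}.
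\end{proof}

\section{Preliminary transformations}\label{sec:prelim}

In this section we turn \eqref{KP} into a cubic Hamiltonian system and construct vector fields that commute with it.

\subsection{Reduction to a cubic system}
Let
\begin{equation}\label{xi}
\xi=(x,y):=\big(q^{-1/2}\Lambda^{3/2}u,\ q^{1/2}\Lambda^{1/2}v\big).
\end{equation}
Up to a power of $\Lambda$, this is the block diagonalization of \cite{BH,HM} in real coordinates. Let $\hh^s$ be the space with norm $\|\xi\|_s^2:=\sum_\omega\omega^{2s-3}|\xi_\omega|^2$, and put $\|\xi\|:=\|\xi\|_{s_0}$. Since $q^{-1}=1-c\sum_\omega\omega^{-1}|x_\omega|^2$, the map \eqref{xi} is an analytic diffeomorphism of $\Pp^s$ onto an open neighborhood of $0$ in $\hh^s$.

Matrices of size $2\times2$ act on the pairs $\xi_\omega=(x_\omega,y_\omega)$. We use
\[
J:=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \sigma:=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
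\]
We identify $\hh^s$ with $h^s$ through $\xi\mapsto\Lambda^{-1}(x+iy)/\sqrt2$. Then $J$ becomes $-i$, and $\G$ becomes $\prod_\omega SO(2)\times O(E_\omega)$.

Let $p:=c\sum_\omega x_\omega\cdot y_\omega$, so that $\dot q=2p$. In the time $\tau$ defined by $d\tau=dt/q$, system \eqref{modes} becomes
\begin{equation}\label{cubic}
\frac{d\xi_\omega}{d\tau}=(\omega J-p\sigma)\xi_\omega .
\end{equation}
The right-hand side is the Hamiltonian vector field $X_K:=J\nabla K$ of
\[
K:=\frac12\sum_\omega\omega|\xi_\omega|^2-\frac{p^2}{2c}.
\]

\subsection{The Lax matrix}
Let $S_\omega$ be the Gram matrix of $(x_\omega,y_\omega)$, and let $S_{-\omega}:=-\sigma S_\omega\sigma$. For $z\in\C$ put
\[
L(z):=I+\frac c2\sum_{\omega\in\pm\Sigma}\frac{S_\omega}{z-\omega},\qquad M(z):=L(z)J,\qquad \DD(z):=\det L(z).
\]
Explicitly,
\[
L_{11}=1+c\sum_{\omega\in\Sigma}\frac{\omega|x_\omega|^2}{z^2-\omega^2},\quad
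L_{12}=cz\sum_{\omega\in\Sigma}\frac{x_\omega\cdot y_\omega}{z^2-\omega^2},\quad
L_{22}=1+c\sum_{\omega\in\Sigma}\frac{\omega|y_\omega|^2}{z^2-\omega^2}.
\]
Hence $L(-z)=\sigma L(z)\sigma$, $L_{11}(0)=q^{-1}$ and $L_{12}(0)=0$. At $z=i\kappa$ one has $L_{11}=U/q$, $L_{12}=-iV$, $L_{22}=qW$ and $\DD=D$.

Set $d_{\pm\omega}:=\omega^{3-2s_0}$, so that $\|\xi\|^2=\sum_{\omega\in\Sigma}|\xi_\omega|^2/d_\omega$. Distinct $\omega,\nu\in\pm\Sigma$ satisfy
\[
|\omega-\nu|\ge\tfrac13\max\{d_\omega,d_\nu\}.
\]
This is clear if $|\omega-\nu|\ge1$. Otherwise $n\ge2$, $|\omega^2-\nu^2|\ge1$ and $|\omega+\nu|\le3\min\{|\omega|,|\nu|\}$.

Let $\Gamma_\omega$ be the positively oriented circle with center $\omega$ and radius $d_\omega/10$, and let $\Gamma:=\bigcup_{\omega\in\pm\Sigma}\Gamma_\omega$. The corresponding closed discs are disjoint. On $\Gamma$ and outside the discs we have $|L-I|\le C\|\xi\|^2$. So, for $\xi$ in a small ball of the complexification of $\hh^{s_0}$, we can define there the principal root $\sqrt\DD$ and
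\[
\Pi:=M/\sqrt\DD,\qquad\text{which satisfies}\quad \Pi^2=-I .
\]

A \emph{weight} is an odd function $\vartheta$ on the union of the discs that is a real polynomial on each disc. We associate with it
\begin{gather*}
F_\vartheta:=\frac1{2\pi ic}\oint_\Gamma\vartheta\sqrt\DD\,dw,\qquad
B_\vartheta(z):=\frac1{2\pi i}\oint_\Gamma\frac{\vartheta(w)\Pi(w)}{w-z}\,dw,\\
\alpha_\vartheta:=\frac q{2\pi i}\oint_\Gamma\frac{\vartheta\,L_{11}}{w^2\sqrt\DD}\,dw,
\end{gather*}
and the vector field $X_\vartheta(\xi)_\nu:=B_\vartheta(\nu)\xi_\nu$, $\nu\in\Sigma$. The functions $F_\vartheta$, $\alpha_\vartheta$ and the matrices $B_\vartheta(\nu)$ are real for real $\xi$.

Each $X_\vartheta$ is tangent to the space of states supported in a given finite subset of $\Sigma$. On such a space only finitely many circles contribute. Statements about finite states always refer to these finite-dimensional spaces.

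\begin{lemma}\label{lem:lax}
On small finite states, $X_\vartheta=J\nabla F_\vartheta$ and
\begin{equation}\label{lax}
X_\vartheta M(z)=[B_\vartheta(z),M(z)],\qquad z\notin\Gamma\cup\pm\Sigma .
\end{equation}
The fields $X_\vartheta$ preserve $\DD$ and commute with each other. Moreover $K=F_\vartheta$ for the weight $\vartheta(w)=w$.
\end{lemma}

\begin{proof}
Fix $w\in\Gamma$. We have $d\DD=\operatorname{tr}(\operatorname{adj}L\,dL)$ and $J\operatorname{adj}L=M$. So the Hamiltonian vector field of $\DD(w)$ has components $B^w(\nu)\xi_\nu$, where
\[
B^w(z):=c\Big(\frac{M(w)}{w-z}-\frac{M(-w)}{w+z}\Big).
\]
This matrix is trace free and $B^w(-z)=\sigma B^w(z)\sigma$. Hence the derivative of $S_\nu J$ along the field is $[B^w(\nu),S_\nu J]$, for all $\nu\in\pm\Sigma$.

It follows that the derivative of $M(z)$ is $[B^w(z),M(z)]$. Indeed, both are rational in $z$, vanish at infinity, are regular at $z=\pm w$, and have simple poles with the same residues at the points $\nu$. Since $\DD=\det M$, we get $\{\DD(z),\DD(w)\}=0$, and so the $F_\vartheta$ are in involution.

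Now multiply $B^w$ by $\vartheta(w)/(4\pi ic\sqrt{\DD(w)})$ and integrate over $\Gamma$. Since $\vartheta$ is odd and $\DD$ is even, the two terms of $B^w$ give the same contribution, and the result is $B_\vartheta$. This proves $X_\vartheta=J\nabla F_\vartheta$ and \eqref{lax}.

Finally $\DD(w)=1+2cKw^{-2}+O(w^{-4})$ at infinity. The last claim follows by deforming $\Gamma$ into a large circle.
\end{proof}

A map $N$ is called a \emph{cubic multiplier} if $N(\xi)_\nu=N_\nu(\xi)\xi_\nu$, where the matrices $N_\nu$ are holomorphic on a complex ball of $\hh^{s_0}$, real for real $\xi$, and satisfy $\sup_\nu|N_\nu(\xi)|\le C\|\xi\|^2$. Such a map is analytic on the intersection of the ball with each $\hh^s$, $s\ge s_0$, and
\[
\|N(\xi)\|_s\le C\|\xi\|^2\|\xi\|_s .
\]

\begin{lemma}\label{lem:est}
Uniformly for weights with $|\vartheta|\le4\pi$, the map $\xi\mapsto\big(X_\vartheta(\xi)_\nu-\vartheta(\nu)J\xi_\nu\big)_\nu$ is a cubic multiplier, and $\alpha_\vartheta$ is holomorphic with $|\alpha_\vartheta|\le C\|\xi\|^2$.
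\end{lemma}

\begin{proof}
Define $\Pi_\omega$ like $\Pi$, but omitting from $L$ the term with pole at $\omega$. In the disc around $\omega$ it is holomorphic and equals $J+O(\|\xi\|^2)$. On $\Gamma_\omega$ we have $\Pi-\Pi_\omega=O(|\xi_{|\omega|}|^2/d_\omega)$.

In the integral over $\Gamma_\omega$ that appears in $B_\vartheta(\nu)$, the term $\Pi_\omega$ contributes $\vartheta(\nu)\Pi_\nu(\nu)$ if $\omega=\nu$, and $0$ otherwise. The difference $\Pi-\Pi_\omega$ contributes $O(|\xi_{|\omega|}|^2/d_\omega)$, because $|w-\nu|\ge d_\omega/10$ on $\Gamma_\omega$. Summing over $\omega$ gives the bound. Holomorphy follows because the partial sums are holomorphic and uniformly bounded. The same argument applies to $\alpha_\vartheta$, since $L_{11}/\sqrt\DD=\Pi_{12}$ and $|w|\ge9/10$ on the discs.
\end{proof}

\section{Normal form: first step}\label{sec:first}

We now normalize \eqref{cubic} at all orders at once.

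\begin{proposition}\label{prop:first}
There are a ball $\BB$ centered at $0$ in $\hh^{s_0}$, an analytic diffeomorphism $\Psi$ of a neighborhood of $0$ onto $\BB$, and a $\G$-equivariant vector field $Z$, with the following properties.
\begin{enumerate}
\item[(i)] The maps $\Psi-\Id$, $\Psi^{-1}-\Id$ and $Z$ are cubic multipliers.
\item[(ii)] On finite states, $\Psi$ transforms $X_K$ into $Y(\eta):=\Lambda J\eta+Z(\eta)$.
\item[(iii)] The flow $\varphi^\tau$ of $Y$ is global and jointly continuous on $\BB\cap\hh^s$, for all $s\ge s_0$. It has the form $\varphi^\tau(\eta)_\omega=e^{\tau\Xi_\omega}\eta_\omega$, with $\Xi_\omega\in\mathfrak{so}(2)\oplus\mathfrak o(E_\omega)$ depending on $\eta$.
\end{enumerate}
\end{proposition}

We identify a real sequence $\theta=(\theta_\omega)_{\omega\in\Sigma}$ with the weight equal to $\pm\theta_\omega$ on the disc around $\pm\omega$. By Lemma \ref{lem:est} and Gronwall's inequality, the time-one map $A^\theta$ of $X_\theta$ is defined on a fixed complex ball for $\|\theta\|_\infty\le4\pi$. Moreover $e^{-\theta J}A^\theta-\Id$ is a cubic multiplier, uniformly in $\theta$. By dominated convergence its matrices are continuous in $\theta$ for the product topology.

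By Lemma \ref{lem:lax}, $A^\theta\circ A^{\theta'}=A^{\theta+\theta'}$ on small finite states, for $\|\theta\|_\infty,\|\theta'\|_\infty\le2\pi$. We shrink the balls finitely many times without further mention.

\begin{lemma}\label{lem:per}
Let $\mathbf 1_\omega$ be the indicator sequence of $\omega$. On small finite states, the flow of $X_{\mathbf 1_\omega}$ is $2\pi$-periodic.
\end{lemma}

\begin{proof}
Along an orbit, let $B(z,t):=B_{\mathbf 1_\omega}(z)$, and solve $\partial_tg=Bg$ with $g(z,0)=I$. Then $\xi_\nu(t)=g(\nu,t)\xi_\nu(0)$. The matrices $B$ and $g$ are holomorphic in $z$ off $\Gamma_\omega\cup\Gamma_{-\omega}$, and they extend holomorphically across these circles from either side. Also $g\to I$ as $z\to\infty$.

On $\Gamma_{\pm\omega}$ the boundary values satisfy $B_{\rm in}-B_{\rm out}=\pm\Pi$. By \eqref{lax} and the conservation of $\DD$, we have $\Pi(z,t)=g_{\rm out}\Pi(z,0)g_{\rm out}^{-1}$ there. Therefore
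\[
\partial_t(g_{\rm out}^{-1}g_{\rm in})=\pm\Pi(z,0)\,g_{\rm out}^{-1}g_{\rm in},\qquad\text{that is,}\qquad g_{\rm in}=g_{\rm out}\,e^{\pm t\Pi(z,0)} .
\]
Since $\Pi^2=-I$, there is no jump at $t=2\pi$. So $g(\cdot,2\pi)$ is entire, and it equals $I$ by Liouville's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:first}]
{\bf Averaging.} Let $d\theta$ be the product probability measure on $[-\pi,\pi]^\Sigma$, and define
\[
\Psi(\xi):=\int e^{-\theta J}A^\theta(\xi)\,d\theta .
\]
Then $\Psi(\xi)_\nu=(I+G_\nu(\xi))\xi_\nu$, and $\Psi-\Id$ is a cubic multiplier. By the inverse function theorem $\Psi$ is invertible near $0$. The inverse has the same form, with matrices $(I+G_\nu\circ\Psi^{-1})^{-1}$.

On finite states, the group law, Lemma \ref{lem:per} and the translation invariance of Haar measure give
\begin{equation}\label{equi}
\Psi\circ A^\theta=e^{\theta J}\Psi .
\end{equation}
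Differentiating, we see that $\Psi$ transforms $X_\theta$ into $\eta\mapsto\theta J\eta$. This holds for every sequence $\theta$, since only finitely many entries matter.

Split the weight $w$ as $\omega+\vartheta_*(w)$ on the disc around $\omega$. The first part corresponds to the sequence $\theta_\omega=\omega$. Hence (ii) holds with
\[
Z:=(d\Psi\,X_{\vartheta_*})\circ\Psi^{-1}.
\]
Since $|\vartheta_*|\le1$ and $\vartheta_*(\nu)=0$, the field $X_{\vartheta_*}$ is a cubic multiplier by Lemma \ref{lem:est}. By Cauchy's estimates for the $G_\nu$, so is $Z$.

\smallskip
{\bf Symmetries.} We check these on finite states; they extend by density. The field $Z$ commutes with $e^{\theta J}$, by \eqref{equi} and because $X_{\vartheta_*}$ commutes with $X_\theta$. The group $\prod_\omega O(E_\omega)$ leaves $L$ unchanged, so it commutes with $X_\vartheta$, $\Psi$ and $Z$. Thus $Z$ is $\G$-equivariant.

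The involution $\xi\mapsto\sigma\xi$ is antisymplectic and preserves $\DD$, so it reverses every $X_\vartheta$. Since also $\sigma e^{\theta J}\sigma=e^{-\theta J}$, it commutes with $\Psi$. Therefore $Z(\sigma\eta)=-\sigma Z(\eta)$.

\smallskip
{\bf The flow.} The equation $d\eta/d\tau=Y(\eta)$ is semilinear, so it is locally well-posed in $\BB\cap\hh^s$. The orbit of $\eta_\omega$ under $SO(2)\times O(E_\omega)$ is determined by the trace and the determinant of its Gram matrix. In particular $\sigma\eta\in\G\eta$.

Let $P$ be one of these traces or determinants. The function $dP(\eta)Y(\eta)$ is $\G$-invariant and odd under $\sigma$, so it vanishes. Hence the flow preserves every $\G$-orbit, and it is global.

As $\varphi^\tau(\eta)_\omega$ stays on the compact orbit of $\eta_\omega$, its derivative at $\tau=0$ is tangent to that orbit. So $Y(\eta)_\omega=\Xi_\omega\eta_\omega$ for some $\Xi_\omega$ in the Lie algebra. By equivariance, $(e^{\tau\Xi_\omega}\eta_\omega)_\omega$ solves the equation, and hence equals $\varphi^\tau(\eta)$.
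\end{proof}

\section{Normal form: second step}\label{sec:second}

We return to the original time, and regard $q$ as a function of $\eta=\Psi(\xi)$. Define a flow on $\BB$ by
\begin{equation}\label{St}
\mathcal S^t(\eta):=\varphi^\tau(\eta),\qquad\text{where}\quad t=\int_0^\tau q(\varphi^{\tau'}(\eta))\,d\tau' .
\end{equation}
It is jointly continuous on each $\BB\cap\hh^s$. For finite $\eta$ it is the flow of \eqref{KP} in the new coordinates. By continuity it gives solutions of \eqref{KP} for all $\eta\in\BB$, and these are unique since $s_0\ge3/2$ (see \cite{AP} or Section \ref{sec:cons}).

The function
\[
\bar q(\eta):=\int q(e^{\theta J}\eta)\,d\theta=1+O(\|\eta\|^2)
\]
is analytic and $\G$-invariant. In particular it is constant along $\varphi^\tau$.

\begin{proposition}\label{prop:second}
There is a map $\Theta$, which is a homeomorphism of $\BB\cap\hh^s$ for every $s\ge s_0$ and preserves each $|\eta_\omega|$, such that $\Theta\circ\mathcal S^t=\varphi^{t/\bar q}\circ\Theta$.
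\end{proposition}

\begin{proof}
We first work on finite states, in the variable $\xi$. Evaluating \eqref{lax} at $z=0$ gives $X_\theta(q^{-1})=2B_\theta(0)_{11}\,q^{-1}$. Since $M_{11}=-L_{12}$, this means
\[
X_\theta q=\frac{2q}{2\pi i}\oint_\Gamma\frac{\theta\,L_{12}}{w\sqrt\DD}\,dw .
\]
The first identity in \eqref{UVW}, which is rational in $\kappa$, reads $X_K(qL_{11}(w))=2wqL_{12}(w)$. As $X_K\DD=0$, we obtain
\begin{equation}\label{closed}
X_\theta q=X_K\alpha_\theta .
\end{equation}
By Lemma \ref{lem:est}, the function
\[
\chi(\xi):=-\int\!\!\int_0^1\alpha_\theta\big(A^{\rho\theta}(\xi)\big)\,d\rho\,d\theta
\]
is continuous near the origin of $\hh^{s_0}$. The maps $A^{\rho\theta}$ preserve $X_K$. So \eqref{closed} and \eqref{equi} give
\[
X_K\chi=-\int\big(q\circ A^\theta-q\big)\,d\theta=q-\bar q .
\]
Now regard $\chi$ as a function of $\eta$. The relation between $t$ and $\tau$ in \eqref{St} becomes
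\begin{equation}\label{time}
t=\bar q(\eta)\,\tau+\chi(\varphi^\tau(\eta))-\chi(\eta),
\end{equation}
first for finite $\eta$ and then, by continuity, on all of $\BB$.

Define $\Theta(\eta):=\varphi^{\chi(\eta)/\bar q(\eta)}(\eta)$. It is continuous and preserves each $|\eta_\omega|$. The conjugacy relation is exactly \eqref{time}, and it shows that the continuous map $\eta\mapsto\mathcal S^{-\chi(\eta)}(\eta)$ is a right inverse of $\Theta$. To see that it is also a left inverse, apply \eqref{time} at the point $\Theta(\eta)$ with $\tau=-\chi(\eta)/\bar q(\eta)$. This gives $t=-\chi(\Theta(\eta))$, so that $\mathcal S^{-\chi(\Theta(\eta))}(\Theta(\eta))=\eta$.
\end{proof}

\section{Conservative solutions}\label{sec:cons}

In this section the data are arbitrarily large. We prove compactness, uniqueness, and conservation of energy for $s>9/8$.

\subsection{Compactness}

\begin{lemma}\label{lem:compact}
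Let $s\ge1$ and $T>0$, and let $\mathcal K\subset\Pp^s$ be compact. The conservative solutions on $[-T,T]$ with data in $\mathcal K$ form a precompact subset of $C([-T,T];\Pp^s)$.
\end{lemma}

\begin{proof}
Constants depend on $\mathcal K$, $T$ and $s$. Conservation of $\E$ bounds $\|v\|_{L^2}$ and $q^{-1}$, and hence $\|u\|_{L^2}$. If $c<0$, then $q\le1$. If $c>0$, fix $\kappa$ so that $D_\kappa\ge1/2$ on $\mathcal K$. By \eqref{coer} we have $1-D\ge ca/q=1-U/q$, so
\[
q\le2U\le2\big(1+c\kappa^2\|u\|_{L^2}^2\big)\le C .
\]
In both cases $C^{-1}\le q\le C$. Now \eqref{coer} and the conservation of $D$ give
\begin{equation}\label{tails}
e_\kappa(t)\le Ce_\kappa(0)\qquad\text{for all }\kappa\ge1 .
\end{equation}

We claim that the tails $\sum_{\omega\ge N}\omega^{2s-2}I_\omega(t)$ tend to $0$ uniformly as $N\to\infty$. For $s=1$, take $\kappa=N$ in \eqref{tails}. For $1<s<2$, use
\[
\int_N^\infty\kappa^{2s-3}e_\kappa\,d\kappa=\sum_\omega\omega^{2s-2}I_\omega\int_{N/\omega}^\infty\frac{\rho^{2s-3}}{1+\rho^2}\,d\rho .
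\]
This quantity controls the tail, and at $t=0$ it tends to $0$ uniformly on $\mathcal K$. For $s\ge2$, the case $s=3/2$ bounds $\dot q$. Gronwall's inequality for $q^{-1}\omega^2|u_\omega|^2+q|v_\omega|^2$ then gives $I_\omega(t)\le CI_\omega(0)$.

By \eqref{modes}, each component is uniformly Lipschitz in time. The Arzel\`a-Ascoli theorem concludes the proof.
\end{proof}

\subsection{Uniqueness}
Let $\rho$ be a continuous positive function on $[0,\infty)$ that is eventually constant. Let $\psi$ be the decaying solution of $\ddot\psi=\kappa^2\rho^2\psi$, and put
\[
\mathfrak m_\rho(\kappa):=-\frac{\dot\psi(0)}{\kappa\psi(0)} .
\]
We use the following special case of the main theorem of \cite{LW}.

\begin{theorem}[Langer-Woracek]\label{thm:LW}
Suppose that $\mathfrak m_{\rho_1}(\kappa)-\mathfrak m_{\rho_2}(\kappa)=O(e^{-\gamma\kappa})$ as $\kappa\to+\infty$, for some $\gamma>0$. Then $\rho_1=\rho_2$ on some interval $[0,t_0]$ with $t_0>0$.
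\end{theorem}

To match the language of \cite{LW}, note that $i\mathfrak m_\rho(\kappa)$ is the Weyl coefficient, at the point $i\kappa$, of the canonical system with Hamiltonian $\operatorname{diag}(\rho^2,1)$. The theorem of \cite{LW} says that exponentially close Weyl coefficients force the Hamiltonians to agree on an initial interval, up to reparametrization. Here the reparametrization is the identity, because the second diagonal entry equals $1$.

\begin{proposition}\label{prop:uniq}
Two conservative solutions on $[0,T]$ with the same datum coincide.
\end{proposition}

\begin{proof}
Consider one of them, and let $\rho:=1/q$, extended by $\rho(T)$ for $t\ge T$. By Lemma \ref{lem:gen}, $D$ is constant in time. Also $D\to1$, $V\to0$ and $U\to q$ as $\kappa\to\infty$, uniformly on $[0,T]$. So for large $\kappa$ the function
\[
w:=\frac{\sqrt D-V}{U}
\]
is positive and bounded uniformly in $\kappa$. From $D=UW+V^2$ we get $W/U=w^2+2wV/U$. Hence, by \eqref{UVW},
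\begin{equation}\label{ric}
\dot w=-\kappa\Big(\rho^2-\frac WU\Big)-\frac{2\kappa wV}U=\kappa(w^2-\rho^2).
\end{equation}

The function $w_+:=-\dot\psi/(\kappa\psi)$ also solves \eqref{ric}, with $w_+(T)=\rho(T)$. Solving backwards from $T$, we see that $\min\rho\le w_+\le\max\rho$. Since $\frac d{dt}(w-w_+)=\kappa(w+w_+)(w-w_+)$, it follows that
\[
|w(0)-\mathfrak m_\rho(\kappa)|\le Ce^{-\kappa T\min\rho}.
\]

The number $w(0)$ depends only on $\kappa$ and the datum. By Theorem \ref{thm:LW}, the two solutions have the same $q$ on some interval $[0,t_0]$. So they coincide there, by \eqref{modes}. Applying this at the last time up to which they agree completes the proof.
\end{proof}

\subsection{Conservation of energy}

\begin{proposition}\label{prop:energy}
A solution on a compact interval that is bounded in $X^s$, for some $s>9/8$, is conservative.
\end{proposition}

\begin{proof}
We may assume that $\beta:=2(s-1)\in(\frac14,1)$. Both $\omega^2/(\omega^2+\kappa^2)$ and $\kappa\omega/(\omega^2+\kappa^2)$ are at most $(\omega/\kappa)^\beta$. So Lemma \ref{lem:gen} gives
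\begin{equation}\label{holder}
|U_\kappa-q|+|D_\kappa-1|\le C\kappa^{-\beta},\qquad|\dot U_\kappa|\le C\kappa^{1-\beta},\qquad U_\kappa\ge C^{-1}.
\end{equation}

For $\phi\in C^1$ define, by integration by parts,
\begin{equation}\label{stielt}
\int_{t_0}^{t_1}\phi\,d\E:=\phi(t_1)\big(\E(t_1)-\E(t_0)\big)-\int_{t_0}^{t_1}\dot\phi\,\big(\E-\E(t_0)\big)\,dt .
\end{equation}
This is linear in $\phi$ and additive over intervals. By \eqref{defect},
\begin{equation}\label{small}
\int_{t_0}^{t_1}U_\kappa\,d\E=D_\kappa(t_1)-D_\kappa(t_0)=O(\kappa^{-\beta}).
\end{equation}

Suppose that $\E$ is H\"older continuous with exponent $\theta\ge0$; this is true for $\theta=0$. Let $h:=t_1-t_0\le1$ and $\kappa_j:=2^j/h$. By \eqref{holder} and \eqref{stielt},
\[
\int_{t_0}^{t_1}U_{\kappa_0}\,d\E=U_{\kappa_0}(t_1)\big(\E(t_1)-\E(t_0)\big)+O\big(h\kappa_0^{1-\beta-\theta}\big).
\]
Splitting $[t_0,t_1]$ into $2^j$ intervals of length $1/\kappa_j$, we get in the same way
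\[
\int_{t_0}^{t_1}(U_{\kappa_{j+1}}-U_{\kappa_j})\,d\E=O\big(2^j\kappa_j^{-\beta-\theta}\big)=O\big(h\kappa_j^{1-\beta-\theta}\big).
\]
Sum over $j<N$ and use \eqref{small} with $\kappa=\kappa_N$. For every $N\geq0$ we find
\begin{equation}\label{boot}
|\E(t_1)-\E(t_0)|\le C\kappa_N^{-\beta}+Ch\sum_{j=0}^N\kappa_j^{1-\beta-\theta}.
\end{equation}

If $\beta+\theta>1$, let $N\to\infty$. The right-hand side becomes $Ch^{\beta+\theta}=o(h)$, so $\E$ is constant. If $\beta+\theta<1$, choose $\kappa_N$ comparable to $h^{-1/(1-\theta)}$. Then \eqref{boot} shows that $\E$ is H\"older continuous with exponent $\beta/(1-\theta)$.

Hence, if $\E$ is not constant, the supremum $\theta_*$ of its H\"older exponents satisfies $\theta_*\le1-\beta$ and $\theta_*\ge\beta/(1-\theta_*)$. This gives $\beta\le\theta_*(1-\theta_*)\le\frac14$, a contradiction.
\end{proof}

\begin{remark}
The proofs of Propositions \ref{prop:uniq} and \ref{prop:energy} use only the spectral theorem. They remain valid when $-\Delta$ is replaced by any nonnegative self-adjoint operator, which is the setting of \cite{CKV}.
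\end{remark}

\section{Non-conservative solutions}\label{sec:non}

Let $f$ be as in Theorem \ref{thm:98}, and put $b:=f'(0)$ and $F(y):=\int_0^yf$. The energy of \eqref{genK} is $\frac12\big(\|v\|_{L^2}^2+F(\|\nabla u\|_{L^2}^2)\big)$. Define
\[
\lambda_j:=2^{2^j-j},\qquad\delta_{j+1}:=j\,\frac{\lambda_{j-1}}{\lambda_j}=j\,2^{1-2^{j-1}} .
\]
Then $\lambda_{j+1}^{1/4}\delta_{j+1}=j\,2^{(3-j)/4}$. Hence $\sum_j\lambda_j^{1/4}\delta_j<\infty$, and as $j\to\infty$
\begin{equation}\label{scales}
\delta_{j+1}=o(\delta_j),\qquad\lambda_j=o(\lambda_{j+1}),\qquad\lambda_{j-1}=o(\lambda_j\delta_{j+1}).
\end{equation}
Fix unit vectors $\phi_j\in E_{\lambda_j}$. We show that the energy can be made to follow a prescribed profile, without changing the datum.

\begin{proposition}\label{prop:non}
Let $j_0$ be sufficiently large. Let $\gamma\in C^1([0,\infty))$ satisfy $\gamma(0)=0$, $|\gamma|\le\frac14$ and $|\dot\gamma|\le1$. Then \eqref{genK} has a solution in $C([0,\infty);X^{9/8})$ with datum
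\begin{equation}\label{datum}
u_0=0,\qquad v_0=\sum_{j\ge j_0}\sqrt{2\delta_j}\,\phi_j,
\end{equation}
such that, for all $t\ge0$,
\begin{equation}\label{profile}
\Big|\delta_{j_0}^{-1}\big(\|v\|_{L^2}^2+F(\|\nabla u\|_{L^2}^2)\big)-2-\gamma(t)\Big|\le\frac1{100}.
\end{equation}
\end{proposition}

\begin{proof}
Below, $O(\cdot)$ and $o(\cdot)$ are uniform in $j$, $N$, $t$ and $\gamma$, and $o(\cdot)$ refers to the limit $j_0\to\infty$.

\smallskip
{\bf Step 1: a truncated system with feedback.} Fix $N\geq j_0$. For real unknowns $x_j(t)$, $j_0\le j\le N$, put $y_{j_0-1}:=0$ and
\begin{gather*}
Y_j:=\lambda_j^2x_j^2,\qquad y_j:=\sum_{l=j_0}^jY_l,\\
h_j:=\dot x_j^2+F(y_j)-F(y_{j-1}),\qquad p_j:=\frac{2\lambda_jx_j\dot x_j}{\delta_j}.
\end{gather*}
Thus $h_j$ is twice the energy of the mode $j$, and $\dot Y_j=\lambda_j\delta_jp_j$. Define targets $g_j$ and errors $\epsilon_j$ recursively by
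\[
g_{j_0}:=\gamma(t),\qquad\epsilon_j:=\frac{h_j}{\delta_j}-2-g_j,\qquad g_{j+1}:=100\,\operatorname{sgn}(b)\,p_j\epsilon_j .
\]
These are $C^1$ functions of $(t,x,\dot x)$. We solve
\begin{equation}\label{trunc}
\ddot x_j+\lambda_j^2m\,x_j=0,\qquad m:=f\big(y_N+\tfrac12\delta_{N+1}(2+g_{N+1})\big),
\end{equation}
with $x_j(0)=0$ and $\dot x_j(0)=\sqrt{2\delta_j}$. All the $\epsilon_j$ vanish at $t=0$.

Let $\varrho:=10^{-3}$. Suppose that on $[0,T]$ we have $y_N\le5\delta_{j_0}$ and $|\epsilon_j|\le\varrho$ for all $j$. We shall prove that then $y_N\le4\delta_{j_0}$ and $|\epsilon_j|\le\varrho/2$. By continuity, the solution is therefore global and obeys these bounds for all $t\geq0$.

\smallskip
{\bf Step 2: pointwise estimates.} We have $Y_j+\dot x_j^2=(1+o(1))h_j$. By induction on $j$, it follows that
\begin{equation}\label{sizes}
|g_j|\le0.3,\qquad\tfrac32\delta_j\le Y_j+\dot x_j^2\le3\delta_j,\qquad|p_j|\le3,
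\end{equation}
and also $|g_{N+1}|\le0.3$. Hence $y_N\le4\delta_{j_0}$, $m=1+o(1)$ and $\dot p_j=O(\lambda_j)$.

Let $r_j:=y_N-y_j+\frac12\delta_{N+1}(2+g_{N+1})$, so that $m=f(y_j+r_j)$ and $r_j=O(\delta_{j+1})$. By \eqref{trunc},
\begin{align*}
\dot h_j&=\big(f(y_j)-m\big)\dot Y_j+\big(f(y_j)-f(y_{j-1})\big)\dot y_{j-1}\\
&=-(b+o(1))\,r_j\lambda_j\delta_jp_j+O(\delta_j\lambda_{j-1}).
\end{align*}
We claim that
\begin{equation}\label{epsdot}
\dot\epsilon_j=-b\lambda_jr_jp_j+o(\lambda_j\delta_{j+1})=O(\lambda_j\delta_{j+1}).
\end{equation}
By \eqref{scales}, this holds as soon as $\dot g_j=O(\lambda_{j-1})$, which is true for $j=j_0$. In turn, \eqref{epsdot} gives $|\dot\epsilon_j|\le\lambda_j$ for large $j_0$. Then $\dot g_{j+1}=O(\lambda_j)$, with a constant that does not depend on $j$. So \eqref{epsdot} follows by induction.

For $j<N$ let $P_j:=x_{j+1}\dot x_{j+1}=O(\delta_{j+1}/\lambda_{j+1})$. Then
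\[
\dot P_j=\dot x_{j+1}^2-mY_{j+1}=h_{j+1}-2Y_{j+1}+o(\delta_{j+1}).
\]
Since $r_j=Y_{j+1}+o(\delta_{j+1})$, we obtain
\begin{equation}\label{virial}
r_j=\tfrac12\delta_{j+1}\big(2+g_{j+1}+\epsilon_{j+1}+o(1)\big)-\tfrac12\dot P_j .
\end{equation}
This also holds for $j=N$, with $\epsilon_{N+1}:=0$ and $P_N:=0$.

\smallskip
{\bf Step 3: averaging over one oscillation.} Let $[t_0,t_1]\subset[0,T]$ have length $\pi/\lambda_j$. Since $m=1+o(1)$, on this interval $(\lambda_jx_j,\dot x_j)/\sqrt{\delta_j}$ is within $o(1)$ of a uniform rotation with speed $\lambda_j$. Together with \eqref{sizes} and \eqref{epsdot}, this gives
\[
p_j=A\sin(2\lambda_jt+\varphi_0)+o(1),\qquad\epsilon_j=\epsilon_j(t_0)+o(1),
\]
for some constants $A\in[\frac32,3]$ and $\varphi_0$. Consequently
\begin{gather*}
\lambda_j\int_{t_0}^{t_1}p_j\,dt=o(1),\qquad\lambda_j\int_{t_0}^{t_1}|p_j|\,dt=2A+o(1),\\
\lambda_j\int_{t_0}^{t_1}p_j^2\,dt=\frac\pi2A^2+o(1).
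\end{gather*}
An integration by parts gives
\[
\lambda_j\int_{t_0}^{t_1}\dot P_j\,p_j\,dt=O(\lambda_j\delta_{j+1}/\lambda_{j+1})=o(\delta_{j+1}).
\]
Insert \eqref{virial} and the definition of $g_{j+1}$ into \eqref{epsdot}, and integrate. We find
\[
\epsilon_j(t_1)-\epsilon_j(t_0)=-\frac{|b|}2\,\delta_{j+1}\big(50\pi A^2\epsilon_j(t_0)+R\big),\qquad|R|\le2A\varrho+o(1)\le7\varrho .
\]
If $|\epsilon_j(t_0)|\ge\varrho/4$, the first term in the bracket dominates. As the increment is $o(1)$, we then have $|\epsilon_j(t_1)|\le|\epsilon_j(t_0)|$.

Divide $[0,T]$ into consecutive intervals of length $\pi/\lambda_j$, the last one possibly shorter. On each of them $\epsilon_j$ varies by $o(1)$. It follows that $|\epsilon_j|\le\varrho/4+o(1)\le\varrho/2$ on $[0,T]$, as required in Step 1.

\smallskip
{\bf Step 4: the limit $N\to\infty$.} By \eqref{trunc} and \eqref{sizes}, along a subsequence each $x_j$ converges in $C^1$ on compact time intervals. By \eqref{sizes} and $\sum\lambda_j^{1/4}\delta_j<\infty$, the pair $(u,\partial_tu)$ with $u=\sum_jx_j\phi_j$ then converges locally uniformly in $X^{9/8}$. The feedback term in $m$ is $O(\delta_{N+1})$, so the limit solves \eqref{genK} with datum \eqref{datum}. Finally
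\[
\|v\|_{L^2}^2+F(\|\nabla u\|_{L^2}^2)=\sum_jh_j=\delta_{j_0}\big(2+\gamma+\epsilon_{j_0}+o(1)\big),
\]
which gives \eqref{profile}.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm:nf} and Corollary \ref{cor}}
Let $\Phi$ be the inverse of the map $(u,v)\mapsto\Theta(\Psi(\xi))$, where $\xi$ is given by \eqref{xi} and $\hh^s$ is identified with $h^s$. Let $\mathcal F:=1/\bar q-1$ and $\mathcal Z:=Z$. Then (i), (ii) and (iii) follow from Propositions \ref{prop:first} and \ref{prop:second}. If $n=1$, the algebra $\mathfrak o(E_\omega)$ is spanned by the generator of translations, so $\Xi_\omega$ is diagonal in the Fourier basis.

By (iii), each $\zeta_\omega(t)$ is quasi-periodic and has constant norm. So $\zeta(t)$ is a uniform limit in $h^s$ of quasi-periodic functions, and it is almost periodic. It stays in the compact set $\G\zeta(0)$, on which $\Phi$ is uniformly continuous. Hence $\Phi(\zeta(t))$ is almost periodic.

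Finally, $|\Psi(\xi)_\omega|^2$ is conserved. By \eqref{xi} and Proposition \ref{prop:first}(i) it equals $(1+O(\varepsilon^2))\,\omega I_\omega$, uniformly in $\omega$ and $t$. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
Let $\ell$ be a large integer. Take $\{a,b\}=\{\ell^2,(\ell+1)^2\}$ if $n=1$, and $\{a,b\}=\{\ell^2,\ell^2+1\}$ if $n\ge2$. Order them so that
\[
k:=\frac{abc}{a-b}>0 .
\]
Let $u=x_1\phi_1+x_2\phi_2$, with unit vectors $\phi_1\in E_{\sqrt a}$ and $\phi_2\in E_{\sqrt b}$. Then \eqref{KP} reads
\[
\ddot x_1=-aq^{-2}x_1,\qquad\ddot x_2=-bq^{-2}x_2,\qquad q=1+c(ax_1^2+bx_2^2).
\]
Set
\[
P:=\dot x_2^2+\frac bqx_2^2,\qquad M:=x_1\dot x_2-x_2\dot x_1,\qquad N:=\dot x_1\dot x_2+\frac bqx_1x_2 .
\]
Direct differentiation gives
\begin{gather*}
q^2\dot M=(a-b)x_1x_2,\qquad q^2\dot P=2abc\,x_1x_2M,\\
q^2\dot N=(b-a)x_1\dot x_2+bc(ax_1^2-bx_2^2)M .
\end{gather*}
In particular $P-kM^2$ is conserved; it is one of the integrals of \cite{BHMP}. We choose the datum
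\[
x_1=\dot x_2=0,\qquad x_2=\varepsilon b^{-s/2},\qquad\dot x_1^2=\frac b{kq}=\frac{a-b}{caq},
\]
for which $P=kM^2$. The second mode has $X^s$ norm $\varepsilon$. The first has norm $O(\ell^{s-s_0})$, which is at most $\varepsilon^2$ for large $\ell$. The energy is conserved and $a$, $b$ are comparable. So the solution has size $O(\varepsilon)$ in $X^s$, and $\frac12\le q\le2$, for all times.

The pair $(x_2,\dot x_2)$ solves a linear equation, so it never vanishes. Hence $kM^2=P>0$ at all times. Using $\dot x_2M+x_2N=x_1P$, we compute
\[
q^2(\dot NM-N\dot M)=(b-a)x_1^2P+bc(ax_1^2-bx_2^2)M^2=-cb^2x_2^2M^2 .
\]
That is,
\[
\frac d{dt}\frac NM=-\frac{cb^2x_2^2}{q^2}.
\]
By the Cauchy-Schwarz inequality, $(N/M)^2\le k(\dot x_1^2+bx_1^2/q)$, which is bounded. Therefore $\int_\R x_2^2\,dt<\infty$. Since $\dot x_2$ and $\ddot x_2$ are bounded, both $x_2$ and $\dot x_2$ tend to $0$ as $t\to\pm\infty$. This proves the first assertion, with $\omega=\sqrt b$.

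The solution is thus not recurrent. On the other hand, every orbit as in Theorem \ref{thm:nf}(iii) is recurrent, and so is its image under a continuous map. \qed

\subsection{Proof of Theorem \ref{thm:gwp}}
Uniqueness follows from Proposition \ref{prop:uniq} and time reversal. Given a datum in $\Pp^s$, approximate it in $X^s$ by finite data. By Lemma \ref{lem:compact}, a subsequence of the corresponding solutions converges in $C([-T,T];\Pp^s)$ for every $T$. The limit satisfies \eqref{modes} and is conservative.

The same argument applies to any convergent sequence of data in $\Pp^s$. By uniqueness, every subsequential limit of the solutions is the conservative solution with the limit datum. This proves continuous dependence. \qed

\subsection{Proof of Theorem \ref{thm:98}}
Part (i) follows from Propositions \ref{prop:energy} and \ref{prop:uniq}.

For part (ii), note that the datum \eqref{datum} tends to $0$ in $X^{9/8}$ as $j_0\to\infty$. For each sequence of signs $(\iota_k)_{k\ge1}$, choose an admissible $\gamma$ with $\gamma(k)=\iota_k/4$, and apply Proposition \ref{prop:non}. By \eqref{profile}, different sequences give different solutions, and none of them conserves the energy. Since $u_0=0$, they extend to negative times as odd functions of $t$. \qed

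\end{document}
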